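Claude

*Autonomous unpublished manuscript*

Functional Analysis

# Classical limits to all orders for Poisson structures of corank two

**Abstract.** We prove that every smooth Poisson structure on a closed connected surface, except the symplectic sphere, is the classical limit to all orders in ħ of a continuous field of C\*-algebras over [0,1]. Nothing is assumed about its zeros. On closed surfaces other than the sphere, every Hermitian star product is the norm-asymptotic expansion of a product of bounded operators. In higher dimension we obtain the same expansion for Kontsevich's star product, when the Poisson structure has corank at most two along a foliation and its maximal symplectic leaves are dense and have π₂ = 0.

*Mathematics Subject Classification.* Primary 46L65; Secondary 53D55, 53D17, 81Q20.

We start from an all-orders notion of classical limit, modelled on those of Fedosov [F] and Hawkins [H].

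**Definition 1.** *Let $M$ be a closed Poisson manifold and $f\star g=\sum\hbar^kC_k(f,g)$ a Hermitian star product on $M$. A* realization *of $\star$ is a family of linear maps $Q_\hbar:C^\infty(M)\to B(H_\hbar)$, $0<\hbar\le1$, such that:*

1. *$Q_\hbar(\bar f)=Q_\hbar(f)^*$;*
2. *$\|Q_\hbar(f)\|\to\|f\|_\infty$ as $\hbar\to0$;*
3. *$\big\|Q_\hbar(f)Q_\hbar(g)-\sum_{k<N}\hbar^kQ_\hbar(C_k(f,g))\big\|=O(\hbar^N)$ for every $N$.*

*It is* continuous *if the norm of every noncommutative polynomial in the $Q_\hbar(f)$ is continuous on $(0,1]$.*

A realization generates a continuous field of C\*-algebras, with fibre $C(M)$ at $0$, over any sequence of values of $\hbar$ tending to $0$. A continuous realization generates one over $[0,1]$. The sections with an expansion $\sum\hbar^kQ_\hbar(f_k)$ form a dense subalgebra that is stable under $[\cdot,\cdot]/i\hbar$. Thus $C^\infty(M)$ is then the classical limit of the field in the sense of Ramazan [Ra].

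*Notations*

Star products are bidifferential and unital, with $C_0(f,g)=fg$ and $C_1(f,g)-C_1(g,f)=i\{f,g\}$. Hermitian means $\overline{f\star g}=\bar g\star\bar f$. An *equivalence* is a series $1+\hbar T_1+\cdots$ of real differential operators intertwining two products. An *isomorphism* is an equivalence composed with a diffeomorphism.

A family of functions on open subsets of $\mathbb R^d$ is *bounded* if each derivative is uniformly bounded. For differential operators we bound the orders and the coefficients. For formal series we bound each term. For diffeomorphisms we bound the derivatives of positive order of the maps and of their inverses. The sign $\equiv$ means equality up to $O(\hbar^\infty)$ in norm, uniformly in all indices.

A torsion-free connection $\nabla$ determines a globalization $\star^\nabla$ of Kontsevich's product [K, CFT]. In any chart, its $C_k$ is a universal polynomial in the derivatives of the Poisson tensor $\pi$ and of the Christoffel symbols, homogeneous of degree $k$ in $\pi$ [ACG].

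With the parameter $\nu=i\hbar/2$ this product is Hermitian. Indeed, reflection of the half-plane shows that $\nu\mapsto-\nu$ reverses the local product, preserves the connection term of [CFT] and changes the sign of its curvature term. The normalized recursions of [CFT] preserve this symmetry.

Throughout, $M$ is a closed manifold, $\mathcal F$ is a foliation of dimension $2n$, possibly with $M$ as its only leaf, and $\pi$ is a Poisson structure tangent to $\mathcal F$ with
$$\operatorname{rank}\pi\ge 2n-2\quad\text{everywhere.}$$
We form $\star^\nabla$ along the leaves of $\mathcal F$. A symplectic leaf is *maximal* if it has dimension $2n$. We write $Z$ for the set of points near which $\pi$ vanishes identically on the leaf of $\mathcal F$. It is empty unless $n=1$.

**Theorem 1.** *Suppose that the union of $Z$ and of the maximal leaves $L$ with $\pi_2(L)=0$ is dense in $M$. Then $\star^\nabla$ has a realization for a suitable $\nabla$. If $n=1$, any $\nabla$ will do and the realization is continuous.*

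**Theorem 2.** *Let $M$ be a closed connected surface.*

*(i) A Poisson structure on $M$ has a Hermitian star product with a continuous realization if and only if it is not a symplectic structure on $S^2$.*

*(ii) If $M\ne S^2$, every Hermitian star product on $M$ has a realization.*

For $n=1$, Theorem 1 covers every bivector tangent to a two-dimensional foliation, provided no symplectic leaf is a sphere. The zero set may be any closed set, and the vanishing may be of infinite order. In higher dimension, subject to the hypothesis on $\pi_2$, it covers regular Poisson manifolds, log-symplectic manifolds with smooth divisor, and generically symplectic structures without zeros in dimension four. We do not treat higher corank, and for $n>1$ we do not prove continuity at $\hbar>0$.

Ramazan's theorem [Ra, LR] quantizes the linear Poisson structures that come from Lie groupoids. Rieffel [Ri] asked which Poisson manifolds can be quantized by C\*-algebras, and whether Kontsevich's ideas can be adapted to that setting. The general constructions of Li [L] and Clouâtre–Timko [CT] are of first order and do not use the Jacobi identity. Hawkins [H] therefore proposed to require higher order, and found the obstruction for the sphere.

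For symplectic manifolds there are Fedosov's operator representations [F], the first-order result of Natsume–Nest–Peter [NNP], and Toeplitz quantization in bounded geometry [Ko]. Particular degenerate surfaces have been treated, for instance in [KL, NO]. Cren–Lescure–Mohsen [CLM] obtain star products from Toeplitz operators when $\pi$ is induced by a symplectic Lie algebroid. We know of no earlier result giving norm estimates to all orders for arbitrary degeneracies, even on surfaces.

The proof rescales $\pi$ by a Calderón–Zygmund radius, in the manner of Fefferman and Phong [FP]. At that scale every degeneracy takes the form $y\,\partial_x\wedge\partial_y$, and $\hbar$ is unchanged. This gives the maximal leaves a uniform quantum atlas (Sections 1 and 2). The gluing in Section 3 follows Karasev–Maslov [KM] and Fedosov [F]. Continuity in $\hbar$ comes from Dirichlet's box principle (Section 4).

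## 1. The local structure of π

By Weinstein's splitting theorem [W], $M$ has foliated charts $(s,z,t)$, with $s\in\mathbb R^{2n-2}$, $z\in\mathbb R^2$ and plaques $t=\text{const}$, in which
$$\pi=\pi_s+\varphi(z,t)\,\partial_{z_1}\wedge\partial_{z_2},$$
where $\pi_s$ is the standard structure. Fix a finite cover by such charts, each extending beyond its closure, and a subordinate partition of unity $(\theta_i)$. We work on plaques and omit $t$.

For two of these charts we have
$$\varphi'=J\varphi,\qquad \partial z'/\partial s=\varphi\cdot(\text{smooth}),\tag{1}$$
where $J$ is the Jacobian. The first identity follows by comparing $\pi^n$. For the second, the relations $\{s'_a,s'_b\}=\text{const}$ show that $\partial s'/\partial s$ is invertible where $\varphi=0$. One then solves $\{z',s'\}=0$ for $\partial z'/\partial s$.

Put
$$r=\big(|\varphi|+|d\varphi|^2\big)^{1/2}.$$
By (1), a change of chart multiplies $r$ by a factor bounded above and below. For $m\in\operatorname{supp}\theta_i$ with $r(m)>0$, define the *rescaled chart*
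$$\sigma=s-s(m),\qquad \zeta=(z-z(m))/r(m),\qquad |\sigma|,|\zeta|<\delta_0 .$$
In it, $\pi=\pi_\sigma+\varphi_m(\zeta)\,\partial_{\zeta_1}\wedge\partial_{\zeta_2}$, with $\varphi_m(\zeta)=r(m)^{-2}\varphi(z(m)+r(m)\zeta)$. We have
$$|\varphi_m(0)|+|d\varphi_m(0)|^2=1.\tag{2}$$
For $k\ge2$, the derivatives of order $k$ of $\varphi_m$ are $O(r(m)^{k-2})$. Hence the $\varphi_m$ form a bounded family. We take $\delta_0$ so small that $1/2\le r/r(m)\le2$ on every rescaled chart.

**Lemma 3.** *The changes of rescaled charts form a bounded family. There is a connection $\nabla$ such that the expressions of $\star^\nabla$ in the rescaled charts form a bounded family. If $n=1$, this holds for every $\nabla$.*

**Proof.** The radii $r,r'$ of overlapping charts are comparable, and
$$\partial_\sigma^a\partial_\zeta^b\zeta'=r^{|b|}\,r'^{-1}\,\partial_s^a\partial_z^bz' .$$
This is bounded if $b\ne0$. If $b=0$ and $a\neq0$, then $\partial_s^az'=O(|\varphi|)=O(r^2)$ by (1), because $\varphi$ does not depend on $s$. The derivatives of $\sigma'$ are clearly bounded.

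Let $\nabla_i$ be the flat connection of the $i$-th chart, and put $\nabla=\sum\theta_i\nabla_i$. Near a point of $\operatorname{supp}\theta_i$ where $r>0$, $\nabla_i$ is also the flat connection of a rescaled chart. So, by the first assertion, $\nabla$ has bounded Christoffel symbols in all rescaled charts. If $n=1$, rescaling multiplies the Christoffel symbols of any connection by $r(m)$.

In both cases the universal formula for $\star^\nabla$ has bounded coefficients. ∎

We fix this connection and write $\star=\star^\nabla$. Our model is
$$\pi_0=\pi_\sigma+y\,\partial_x\wedge\partial_y .$$

**Lemma 4.** *There are two cubes, $W_0$ centred at the origin and $W_1\subset\{y>0\}$ centred at $(0,0,1)$, with the following property. Each rescaled chart contains an open set that is Poisson diffeomorphic to $(W_0,\pi_0)$ or to $(W_1,\pi_0)$. The point $m$ is sent into the concentric cube of half the size, and these diffeomorphisms form a bounded family.*

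**Proof.** Suppose $|\varphi_m(0)|\le1/2$. By (2) we can rotate $\zeta$ so that $\partial_2\varphi_m(0)\ge1/\sqrt2$. Put
$$y=\varphi_m(\zeta),\qquad x=\int_0^{\zeta_1}\frac{d\zeta_1}{\partial_2\varphi_m},$$
integrating at constant $y$. Then $\{x,y\}=y$. These coordinates cover a cube of radius $2\varepsilon$ about $(0,0,\varphi_m(0))$, with $\varepsilon<1/2$ independent of $m$. We use them when $|\varphi_m(0)|\le\varepsilon/2$, and take $W_0$ of radius $\varepsilon$.

If $|\varphi_m(0)|>\varepsilon/2$, then $|\varphi_m|\ge\varepsilon/4$ on a ball of fixed radius. There we use $x=\zeta_1$ and $y=\exp\int_0^{\zeta_2}d\zeta_2/\varphi_m$. ∎

## 2. The local structure of the star product

Let $\star_0$ be the Moyal product for $\pi_0$ built from the commuting vector fields $\partial_\sigma,\partial_x,y\partial_y$. Where $y\neq0$, it is the ordinary Moyal product in the Darboux coordinates $(\sigma,x,u)$, with $u=\log|y|$.

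**Lemma 5.** *A bounded family of Hermitian star products on $(W_j,\pi_0)$ is carried to $\star_0$ by a bounded family of equivalences.*

**Proof.** We follow the usual induction [GR] and keep track of the bounds. Suppose that the products agree with $\star_0$ below order $k$. The difference at order $k$ is a Hochschild cocycle. Its symmetric part is real, and its skew part is $i$ times a real bivector $\beta$. If $k=1$ then $\beta=0$. If $k\geq2$, the Jacobi identity for commutators gives $[\pi_0,\beta]=0$.

The equation $\beta=L_V\pi_0$ has a solution $V$ that is bounded when $\beta$ is. Indeed, the Poisson complex of $\pi_\sigma$ is the de Rham complex, so the Poincaré homotopy in $\sigma$ reduces the problem to dimension two. There $\beta=\psi\,\partial_x\wedge\partial_y$ and $V=a\partial_x+b\partial_y$, and the equation reads
$$b-y(\partial_xa+\partial_yb)=\psi .$$
Take $b=\psi(x,0)$ on $W_0$ and $b=0$ on $W_1$, and put $a=-\int_0^x(\psi-b)\,y^{-1}dx$.

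An equivalence $\exp(c\hbar^{k-1}V)$, with a fixed real constant $c$, removes $\beta$ and leaves the lower orders unchanged. The remaining difference is a symmetric cocycle, hence the coboundary of a real operator $T$. The Hochschild differential acts on coefficients by a constant matrix. So the coefficients of $T$ can be taken to be fixed linear combinations of those of the cocycle. The equivalence $1\pm\hbar^kT$ completes the step. ∎

**Lemma 6.** *Let $T=\kappa_*\circ(1+\hbar T_1+\cdots)$ be an isomorphism between the restrictions of $\star_0$ to two open sets. Then each $T_j$ is a polynomial in $\partial_\sigma,\partial_x,y\partial_y$ with smooth coefficients.*

**Proof.** The map $\kappa$ is Poisson, so it preserves $D=\{y=0\}$. Restriction to $D$ is a homomorphism from $\star_0$ to the Moyal product in $\sigma$ with parameter $x$.

Suppose that $(Ty)|_D=\hbar^kh+O(\hbar^{k+1})$. Apply $T$ to the relation $[x,y]=i\hbar y$ and restrict to $D$. The right side is $i\hbar^{k+1}h+O(\hbar^{k+2})$. The left side is $O(\hbar^{k+2})$, because $\kappa_*x$ restricts to a Casimir function on $D$. Hence $h=0$, and by induction $Ty$ vanishes on $D$.

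Put $I_l=y^lC^\infty[[\hbar]]$. Then $I_l\star_0I_{l'}\subset I_{l+l'}$. Moreover $y\star_0f=y\,e^{-i\hbar\partial_x/2}f$, so $I_l=y^{\star_0 l}\star_0C^\infty[[\hbar]]$. It follows that $TI_l\subset I_l$. Thus $T_j$ preserves $y^lC^\infty$ for every $l$.

Write $T_j=\sum P_l\,\partial_y^l$, where $P_l$ involves only $\partial_\sigma$ and $\partial_x$. Applying $T_j$ to $y^lh(\sigma,x)$ shows, by induction on $l$, that the coefficients of $P_l$ are divisible by $y^l$. ∎

Let $X$ be the disjoint union of the universal covers of the maximal leaves with $\pi_2=0$. The product $\star$ and the functions on $M$ lift to $X$. We write $B_\delta$ for the ball of radius $\delta$ in $\mathbb R^{2n}$.

**Proposition 7.** *There is $\delta>0$ such that every $p\in X$ has a Darboux chart $\chi_p:B_\delta\to X$ with $\chi_p(0)=p$, together with an isomorphism $\Phi_p$ over $\chi_p^{-1}$ from $\star$ to the Moyal product. They have the following properties.*

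*(a) The $\Phi_pf$ form a bounded family, for $p\in X$ and $f$ in a bounded subset of $C^\infty(M)$.*

*(b) The transitions $\Phi_p\Phi_q^{-1}$ form a bounded family.*

**Proof.** Let $m\in M$ be the image of $p$. Then $r(m)>0$. Lemmas 3, 4 and 5 identify $\star$ near $m$ with $\star_0$ on $W_0$ or $W_1$. In the variables $(\sigma,x,y)$, the functions from $M$ and the transitions are bounded.

We have $y(m)\neq0$. Take the coordinates $(\sigma,x,u)$ and centre them at $m$. For a fixed small $\delta$, the ball $B_\delta$ lies in the concentric cube of three quarters the size. Lift this chart to $X$. Since $\partial_u=y\partial_y$, (a) holds.

For (b), consider a point common to two such charts. The transition between the two cubes is defined on a neighbourhood of fixed size of that point. It satisfies $y'=Jy$, where $J$ is its Jacobian, so $u'=u+\log|J|$. The change of Darboux charts is therefore bounded.

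It remains to bound the operators $T_j$. Where $|y|$ is bounded below this is immediate. Where $|y|$ is small, the neighbourhood meets $\{y=0\}$. Lemma 6 then writes $T_j$ in terms of $y\partial_y$, and Taylor's formula bounds the coefficients obtained by dividing by powers of $y$. ∎

We call a family of formal series $a$ on $X$ *bounded* if the $\Phi_pa$ are bounded. Such families are stable under $\star$.

## 3. The operators $Q_\hbar(f)$

Let $\mathrm{Op}(a)$ be the Weyl quantization on $L^2(\mathbb R^n)$ of a Borel sum of a compactly supported formal symbol $a$. Let $G_w$ be the unitary dilation by $\sqrt\hbar$ followed by the phase-space translation to $w$. A *wave packet at $w$* is a vector with an expansion
$$e^{iS/\hbar}\,G_w\sum_k\hbar^{k/2}v_k,$$
where $S$ is real and the $v_k$ are Schwartz functions. We use three standard facts.

- **(W)** $\mathrm{Op}(a)$ is bounded uniformly in $\hbar$. Modulo $O(\hbar^\infty)$, $\mathrm{Op}$ is a $*$-homomorphism for the Moyal product [Z, Ch. 4].
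- **(E)** Let $V$ be the time-one propagator of $\mathrm{Op}(H_t)/\hbar$, with $H_t$ real and compactly supported. Then $V\mathrm{Op}(a)V^*\equiv\mathrm{Op}(Ea)$, where $E$ is an automorphism of the Moyal product over the classical flow [Z, Ch. 11].
- **(C)** Such a $V$ sends a wave packet at $w$ to a wave packet at the image of $w$ under the flow [CR].

Each estimate involves finitely many seminorms. These facts therefore hold uniformly on bounded families with supports in a fixed compact set.

By Proposition 7(b) and a partition of unity, $X$ has a Riemannian metric uniformly equivalent to the Euclidean metric in every chart. It is complete. Choose $\delta'$, and then $\delta_1$, so that:

- $\chi_p^{-1}\chi_q$ is defined on $B_{\delta'}$ whenever $d(p,q)\le\delta_1$;
- $\chi_q(B_{\delta'/3})$ contains the ball of radius $4\delta_1$ about $q$.

Choose $\rho$ so that each $\chi_p(B_{4\rho})$ has diameter at most $\delta_1/2$. Take a uniformly separated net $(p_\alpha)$ such that the sets $\chi_\alpha(B_{\rho/2})$ cover $X$, and put $V_\alpha=\chi_\alpha(B_\rho)$. Call $\alpha$ and $\beta$ *adjacent* if $V_\alpha\cap V_\beta\ne\emptyset$.

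Comparing volumes shows that each index has a bounded number of neighbours. For small $\rho$, the neighbours of $V_\alpha$ are convex in the chart $\chi_\alpha$, so the cover is good. Each component of $X$ is simply connected and has $H_2=\pi_2=0$. Hence the nerve $\mathcal N$ of the cover satisfies
$$H^2(\mathcal N;\mathbb R)=H^2(\mathcal N;U(1))=0.\tag{3}$$
We use ordered cochains, with coboundary $\partial$.

**Lemma 8.** *For adjacent $\alpha,\beta$ there are unitaries $U_{\alpha\beta}=U_{\beta\alpha}^*$, with $U_{\alpha\alpha}=1$, such that*
$$U_{\alpha\beta}\,\mathrm{Op}(\Phi_\beta a)\,U_{\beta\alpha}\equiv\mathrm{Op}(\Phi_\alpha a)$$
*for bounded families $a$ supported within $2\delta_1$ of $p_\alpha$ or of $p_\beta$. They are products of two propagators of bounded families of Hamiltonians.*

**Proof.** Choose an order on each pair, and put $T=\Phi_\alpha\Phi_\beta^{-1}$ and $\kappa=\chi_\alpha^{-1}\chi_\beta$. The embeddings $w\mapsto(\kappa(\tau w)-\kappa(0))/\tau$, $0<\tau\le1$, join a translate of $\kappa$ to $d\kappa(0)$. This matrix stays in a compact subset of the connected group $Sp(2n,\mathbb R)$.

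So $\kappa$ is joined to the identity by a bounded path of symplectic embeddings of $B_{\delta'}$. Cutting off its Hamiltonian gives a compactly supported flow that ends at $\kappa$ on $B_{\delta'/2}$. Let $V$ and $E$ be given by (E).

On $B_{\delta'/2}$, the automorphism $E^{-1}T$ is $1+O(\hbar)$, so its logarithm is a real derivation. By the Poincaré lemma, applied order by order, this derivation is $i[h,\cdot]$ for a bounded real symbol $h$. Cut off $h$ outside $B_{\delta'/3}$ and put $U_{\alpha\beta}=V\exp(i\,\mathrm{Op}(h))$. ∎

**Lemma 9.** *There are a cocycle $c\in Z^2(\mathcal N;U(1))$ and bounded cocycles $S,a_1,a_2,\ldots\in Z^2(\mathcal N;\mathbb R)$ with the following property. Put*
$$A(\hbar)=S/\hbar+\sum_{k\ge1}\eta(\hbar/\varepsilon_k)\,\hbar^{k/2}a_k,\qquad\lambda=c\,e^{iA(\hbar)},$$
*where $\eta$ is a cutoff equal to $1$ near $0$ and $\varepsilon_k\to0$ fast enough. Then, for bounded families of symbols $a$ supported in $B_\rho$,*
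$$\mathrm{Op}(a)\,U_{\alpha\beta}U_{\beta\gamma}\equiv\lambda_{\alpha\beta\gamma}\,\mathrm{Op}(a)\,U_{\alpha\gamma}.\tag{4}$$

**Proof.** Put $R=U_{\alpha\beta}U_{\beta\gamma}U_{\gamma\alpha}$. By Lemma 8, $R$ commutes modulo $O(\hbar^\infty)$ with the quantizations of symbols supported in $B_{4\rho}$. Its classical flow fixes that ball pointwise.

Let $v$ be the normalized Gaussian, and put $\psi_w=G_wv$ for $w\in B_{2\rho}$. By (C), $R\psi_w$ is a wave packet at $w$. Cut off the symbols of the annihilation operators of $\psi_w$ outside $B_{3\rho}$. The resulting operators kill $\psi_w$ and commute with $R$, modulo $O(\hbar^\infty)$. Every profile of $R\psi_w$ is therefore killed by the standard annihilation operators, and so is a multiple of $v$. Thus
$$R\psi_w\equiv\lambda(w)\psi_w,\qquad\lambda(w)\sim e^{iS(w)/\hbar}\sum_k\hbar^{k/2}c_k(w),$$
with bounded coefficients.

Since $R$ is unitary, $|\lambda(w)|\equiv1$. For $|w-w'|\le\sqrt\hbar$, the number $|\langle\psi_w,\psi_{w'}\rangle|$ is bounded below, so $\lambda(w)\equiv\lambda(w')$. A chain of $O(\hbar^{-1/2})$ such steps gives $\lambda(w)\equiv\lambda(0)$. Since
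$$\mathrm{Op}(a)\equiv(2\pi\hbar)^{-n}\int_{B_{2\rho}}|\psi_w\rangle\langle\psi_w|\,\mathrm{Op}(a)\,dw ,$$
we obtain (4) with the scalar $\lambda(0)$. Taking the logarithm of its expansion defines $c$, $S$ and the real numbers $a_k$.

On a quadruple intersection, reduce $\mathrm{Op}(a)U_{\alpha\beta}U_{\beta\gamma}U_{\gamma\epsilon}$ by (4) in the two possible ways. This gives $\partial\lambda=1+O(\hbar^\infty)$. As this holds for all small $\hbar$, we get successively $\partial S=0$, $\partial c=1$ and $\partial a_k=0$. ∎

The cochain $A(\hbar)$ is an exact cocycle for each $\hbar$, and it is continuous in $\hbar$ for the sup norm. By (3), choose $c'$ with $c\,\partial c'=1$. Call a real 1-cochain $b$ *admissible at $\hbar$* if
$$\|\partial b+A(\hbar)\|_\infty\le e^{-1/\hbar}.$$
Such cochains exist by (3). We impose no bound on $b$ itself. The phases $z=c'e^{ib}$ satisfy
$$z_{\alpha\beta}\,z_{\beta\gamma}\,\lambda_{\alpha\beta\gamma}\equiv z_{\alpha\gamma}.\tag{5}$$
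In particular $z_{\alpha\alpha}\equiv1$ and $z_{\beta\alpha}\equiv\bar z_{\alpha\beta}$.

Let $e^0_\alpha$ be the image under $\Phi_\alpha^{-1}$ of a fixed real bump function supported in $B_\rho$ and equal to $1$ on $B_{\rho/2}$. The series $\Sigma=\sum e^0_\alpha\star e^0_\alpha$ is real and bounded, and its leading term is at least $1$. It therefore has a real bounded inverse square root for $\star$. The series $e_\alpha=e^0_\alpha\star\Sigma^{-1/2}$ are bounded, supported in $V_\alpha$, and satisfy
$$\sum_\alpha\bar e_\alpha\star e_\alpha=1.$$

On $\bigoplus_\alpha L^2(\mathbb R^n)$ define
$$Q_{\hbar,b}(f)_{\alpha\beta}=z_{\alpha\beta}\,\mathrm{Op}\big(\Phi_\alpha(e_\alpha\star f\star\bar e_\beta)\big)\,U_{\alpha\beta}\tag{6}$$
for adjacent $\alpha,\beta$. The other entries are zero.

The Borel sums in (6) can be taken linear in $f$ and continuous in $\hbar$. If the symbol is $\sum\hbar^kD_kf$, use
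$$\sum_k\eta(\hbar/\varepsilon'_k)\,\hbar^kD_k\,\eta(\hbar^{\gamma_k}\Delta)f,$$
where $\Delta$ is a Laplacian on $M$. Choose $\gamma_k>0$ so small that $\|D_k\eta(\hbar^{\gamma_k}\Delta)f\|_{C^k}\le K_k\hbar^{-1}\|f\|_\infty$. Then choose $\varepsilon'_k$ so that the $k$-th term has $C^k$ norm at most $2^{-k}\hbar^{k-2}\|f\|_\infty$.

**Proposition 10.** *Uniformly in the admissible $b$, and in $f,g$ in bounded sets, $Q_{\hbar,b}$ satisfies condition 3 of Definition 1, and $Q_{\hbar,b}(f)^*\equiv Q_{\hbar,b}(\bar f)$. Moreover, there is $c_0>0$ such that, uniformly in $p\in X$,*
$$\|Q_{\hbar,b}(f)\|\ge c_0|f(p)|-O(\hbar^{1/2}).\tag{7}$$
*This remains true if the operator is restricted to the summand given by the component of $p$.*

**Proof.** The rows and columns have a bounded number of nonzero entries, so it suffices to estimate entries. The statement on adjoints follows from Lemma 8.

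By Lemma 8 and (W), the $(\alpha,\gamma)$ entry of $Q_{\hbar,b}(f)Q_{\hbar,b}(g)$ is, modulo $O(\hbar^\infty)$,
$$\sum_\beta z_{\alpha\beta}z_{\beta\gamma}\,\mathrm{Op}\big(\Phi_\alpha(e_\alpha\star f\star\bar e_\beta\star e_\beta\star g\star\bar e_\gamma)\big)\,U_{\alpha\beta}U_{\beta\gamma}.$$
The symbol vanishes unless $V_\alpha\cap V_\beta\cap V_\gamma\ne\emptyset$. By (4) and (5), the sum is
$$z_{\alpha\gamma}\,\mathrm{Op}\big(\Phi_\alpha(e_\alpha\star f\star g\star\bar e_\gamma)\big)\,U_{\alpha\gamma}$$
modulo $O(\hbar^\infty)$. This proves condition 3.

For each $p$ there is an $\alpha$ such that the leading term of $\bar e_\alpha\star e_\alpha$ at $p$ is at least a fixed $c_0>0$. Testing the $(\alpha,\alpha)$ entry on the Gaussian at $\chi_\alpha^{-1}(p)$ gives (7). ∎

We replace $Q_{\hbar,b}(f)$ by $\frac12\big(Q_{\hbar,b}(f)+Q_{\hbar,b}(\bar f)^*\big)$, and put
$$Q_\hbar(f)=f|_Z\ \oplus\bigoplus_{b\text{ admissible at }\hbar}Q_{\hbar,b}(f),$$
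where $f|_Z$ acts by multiplication on $\ell^2(Z)$. On $Z$, every $C_k$ with $k\geq1$ vanishes. Hence $Q_\hbar$ satisfies conditions 1 and 3 of Definition 1.

## 4. The continuous field

A choice of $b$ that is continuous in $\hbar$ on each edge need not be uniformly so, since short loops of $X$ may bound very large areas. This is why we have summed over all admissible cochains.

**Lemma 11.** *Fix $\hbar_0>0$, an integer $d$ and $\varepsilon>0$. If $\hbar,\hbar'$ are close enough to $\hbar_0$, the following holds. For every $b$ admissible at $\hbar$ and every set of $d$ edges, there is $b'$ admissible at $\hbar'$ with $|e^{ib}-e^{ib'}|\le\varepsilon$ on those edges.*

**Proof.** Choose an integer $N\ge2\pi/\varepsilon$ and put $\tau=N^{-d}$. By (3), there is $b_0$ with $\partial b_0=-A(\hbar')$. Put $\theta=b-b_0$. If $\hbar,\hbar'$ are close enough to $\hbar_0$, then
$$\|\partial\theta\|_\infty\le e^{-1/\hbar}+\|A(\hbar)-A(\hbar')\|_\infty\le(1+\tau)\,e^{-1/\hbar'}.$$
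By Dirichlet's principle, there is an integer $q$ with $1\le q\le N^d$ such that $q\tau\theta$ is within $2\pi/N$ of $2\pi\mathbb Z$ on the given edges. Put
$$b'=b-q\tau\theta=b_0+(1-q\tau)\theta.$$
Since $0\le(1-q\tau)(1+\tau)\le1$, this cochain is admissible at $\hbar'$. ∎

**Proposition 12.** *If $n=1$, the norm of every polynomial in the $Q_\hbar(f)$ is continuous on $(0,1]$.*

**Proof.** Let $P_{\hbar,b}$ be the polynomial evaluated on the $Q_{\hbar,b}(f)$, with $\hbar$ near $\hbar_0>0$. Its entries are uniformly bounded, and they vanish beyond a fixed distance from the diagonal.

The factors in (6) other than $z_{\alpha\beta}$ are norm-continuous in $\hbar$, uniformly in $\alpha,\beta$. Indeed, they are quantizations of bounded families of compactly supported symbols, or propagators of such operators.

Each component of $X$ is a complete Riemannian plane. By Jørgensen–Lang [JL, Theorem 2], there is a universal $C$ with the following property. For every $\ell>0$, such a plane has a cover by sets of diameter at most $C\ell$ such that each $\ell$-ball meets at most three of them. Normalizing the truncated distance functions to these sets gives functions $\xi_j$ on the net, with supports of diameter $O(\ell)$, such that
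$$\sum_j\xi_j^2=1,\qquad\sum_j|\xi_j(p_\alpha)-\xi_j(p_\beta)|^2=O\big(d(p_\alpha,p_\beta)^2/\ell^2\big).$$
It follows that $P_{\hbar,b}-\sum_j\xi_jP_{\hbar,b}\xi_j=O(\ell^{-2})$. Writing $1_j$ for the projection given by the support of $\xi_j$, we get
$$\sup_j\|1_jP_{\hbar,b}1_j\|\le\|P_{\hbar,b}\|\le\sup_j\|1_jP_{\hbar,b}1_j\|+O(\ell^{-2}),$$
uniformly in $\hbar$ and $b$.

For fixed $\ell$, each compression $1_jP_{\hbar,b}1_j$ has bounded size and involves the phases on a bounded number of edges. By Lemma 11, $\sup_{b,j}\|1_jP_{\hbar,b}1_j\|$ is continuous at $\hbar_0$. Letting $\ell\to\infty$ shows that $\sup_b\|P_{\hbar,b}\|$ is continuous there. The summand on $Z$ does not depend on $\hbar$. ∎

**Proof of Theorem 1.** In view of Propositions 10 and 12, only condition 2 remains.

The operator $Q_\hbar(1)$ is self-adjoint and $Q_\hbar(1)^2\equiv Q_\hbar(1)$, so $\|Q_\hbar(1)\|\le1+o(1)$. For $C>\|f\|_\infty$, put $h=(C^2-|f|^2)^{1/2}$. Then
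$$Q_\hbar(f)^*Q_\hbar(f)+Q_\hbar(h)^2=C^2Q_\hbar(1)+O(\hbar).$$
Hence $\limsup\|Q_\hbar(f)\|\le\|f\|_\infty$.

Along any sequence $\hbar_j\to0$, the maps $Q_{\hbar_j}$ therefore induce a $*$-homomorphism
$$C(M)\longrightarrow\prod_j B(H_{\hbar_j})\Big/\bigoplus_j B(H_{\hbar_j}).$$
By (7) and the density hypothesis, it is bounded below. It is thus injective, and hence isometric. Since the sequence is arbitrary, condition 2 follows. ∎

**Proof of Theorem 2.** (i) The set $Z\cup\{\pi\ne0\}$ is dense. A maximal leaf is an orientable surface, so it has $\pi_2=0$ unless it is a sphere, in which case it is all of $M$. Theorem 1 therefore gives existence.

Conversely, a continuous realization is a second order strict deformation quantization with parameter set $[0,1]$. Hawkins [H] proved that the parameter set of such a quantization of the symplectic sphere is never connected.

(ii) Fix $\nabla$. Every bivector on a surface is Poisson. So $\star^\nabla$ is defined for any formal series $\pi_\hbar=\pi+\hbar\pi_1+\cdots$ of real bivectors.

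Every Hermitian star product is equivalent to one of these. Indeed, suppose that agreement has been reached below order $k$. The skew part of the difference at order $k$ is removed by changing $\pi_{k-1}$. The symmetric part is a real Hochschild coboundary [GR], and is removed by an equivalence.

By Borel's lemma, choose a smooth family of bivectors $\pi(t)$, $t\in\mathbb R/2\mathbb Z$, whose Taylor series at $0$ is $\sum t^j\pi_j$. Apply the construction to $M\times\mathbb R/2\mathbb Z$, foliated by the copies of $M$. Since $M\ne S^2$, the hypothesis of Theorem 1 holds on each copy.

The resulting operators are direct sums over $t$. Let $Q_\hbar(f)$ be the summand at $t=\hbar$ of the operator attached to $f\otimes1$. The formal symbols in (6) involve only derivatives along $M$, and all estimates are uniform in $t$. Expanding the $C_k$ of $\pi(t)$ in powers of $t$ at $t=\hbar$ gives condition 3 for the product of $\pi_\hbar$. The bound (7) is also uniform in $t$, so condition 2 follows as in the proof of Theorem 1.

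Finally, the estimates are uniform on bounded subsets of $C^\infty(M)$. Composing $Q_\hbar$ with a real linear Borel sum of the equivalence, formed as in Section 3, realizes the given star product. ∎
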